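# Partition relations for triples in non-special orders: the threshold is $\omega^\omega+1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and others asked whether every partial order $P$ with $P\to(\omega)^1_\omega$ satisfies $P\to(\alpha,n)^3$ for all countable $\alpha$ and finite $n$. We show in ZFC that the answer is yes for $\alpha\le\omega^\omega+1$, and no for $\alpha=\omega^\omega+2$ and $n=4$. In particular $\omega_1\to(\omega^\omega+1,n)^3$. The best previous bound, even for $\omega_1$ and $n=4$, was $\omega+\omega+1$.

## 1. Introduction

For a partial order $P$, the relation $P\to(\alpha,n)^3$ means the following. Whenever the three-element chains of $P$ are coloured 0 and 1, there is a chain of type $\alpha$ with all triples of colour 0, or an $n$-element chain with all triples of colour 1. Call $P$ *non-special* if $P\to(\omega)^1_\omega$, that is, every map $P\to\omega$ is constant on some increasing $\omega$-sequence. Examples are $\omega_1$ and all uncountable sets of reals. Powers of $\omega$ are ordinal powers.

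For pairs, Baumgartner and Hajnal [2] and Todorčević [12] showed that non-special linear and partial orders, respectively, satisfy $P\to(\alpha)^2_k$ for all $\alpha<\omega_1$ and $k<\omega$. The corresponding problem for triples is stated by Jones [5], who attributes it to Erdős and others.

> **Problem.** Does every non-special partial order satisfy $P\to(\alpha,n)^3$ for all $\alpha<\omega_1$ and $n<\omega$?

To my knowledge, the best previous results are these, where $m,n<\omega$.

- Erdős and Rado [4]: $\mathbb R\to(\omega+m,4)^3$.
- Milner and Prikry [7, 8]: $\omega_1\to(\omega+m,4)^3$, and later $\omega_1\to(\omega+\omega+1,4)^3$.
- Jones [5]: $P\to(\omega+\omega+1,4)^3$ and $P\to(\omega+m,n)^3$ for every non-special $P$.
- Jones [6]: $\omega_1\to(\omega+\omega+1,n)^3$.

We settle the problem and find the exact threshold, which is the same for all $n\ge4$.

**Theorem A.** Every non-special partial order $P$ satisfies $P\to(\omega^\omega+1,n)^3$ for all $n<\omega$.

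**Theorem B.** There is a non-special tree $T^*$ of size $2^{\aleph_0}$ with $T^*\not\to(\omega^\omega+2,4)^3$.

**Corollary C.** For all $n<\omega$, we have $\omega_1\to(\omega^\omega+1,n)^3$ and $\mathbb R\to(\omega^\omega+1,n)^3$. In $\omega_1$, the set of colour 0 can be taken closed.

For the particular orders $\omega_1$ and $\mathbb R$, the cases $\alpha\ge\omega^\omega+2$ are not decided here.

**Method and credits.** The starting point is Eisworth's treatment [3] of the Raghavan–Todorčević theorem [9] on Galvin's conjecture. He lets the ideal vary through a family of extensions, and keeps track only of projections to a fixed small space. Colours that remain available in every extension then yield "winners": points at which a tree construction can be restarted.

Lemma 4 adapts this idea to triples. We extend a space infinitely often and compare the projections of ultrafilters on the extensions. A pigeonhole argument takes the place of Eisworth's rank argument, so no large cardinal is needed. Section 6 is then a Raghavan–Todorčević construction on a well-founded tree.

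Lemmas 3 and 4 also draw on the Ellis–Numakura proof that idempotents exist. Lemmas 1 and 2 are due in substance to Todorčević [11, 12], and are proved here for completeness. Theorem B uses Kurepa's diagonal argument, and oscillation in the manner of Baumgartner [1] and Todorčević [10].

## 2. Proof of Theorem B

A subset of a tree with no increasing $\omega$-sequence is a countable union of antichains. So a tree is non-special exactly when no map from it to $\omega$ is injective on every chain.

Let $T^*$ be the set of injections from countable ordinals into $\omega$, ordered by extension. If $f:T^*\to\omega$ were injective on chains, the recursion $g(\gamma)=f(g\restriction\gamma)$ would define an injection $\omega_1\to\omega$. Hence $T^*$ is non-special.

Given $e\in T^*$ and $\xi<\eta\le\operatorname{dom}e$, put
$$R(\xi,\eta)=\Big\{\min_{\xi\le\beta\le\gamma}e(\beta):\xi\le\gamma<\eta\Big\},\qquad \Delta(\xi,\eta)=\min R(\xi,\eta).$$
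The set $R(\xi,\eta)$ is finite and depends only on $e\restriction[\xi,\eta)$. For $\xi<\eta<\zeta$,
$$R(\xi,\zeta)=R(\xi,\eta)\cup\{i\in R(\eta,\zeta):i<\Delta(\xi,\eta)\}.\tag{1}$$
For disjoint finite $a,b\subseteq\omega$, let $o(a,b)$ count the elements of $a$ whose successor in $a\cup b$ exists and lies in $b$. Elements of $b$ below $\min a$ do not affect $o(a,b)$.

Consider a three-element chain with domains $\xi<\eta<\zeta$, and compute $R$ from its largest element. Give the chain colour 1 exactly when
$$\Delta(\xi,\eta)>\Delta(\eta,\zeta)\quad\text{and}\quad o\big(R(\xi,\eta),R(\eta,\zeta)\big)=\Delta(\eta,\zeta)+1.\tag{2}$$

**No four-element chain has all triples of colour 1.** Suppose one does, with domains $\xi<\eta<\zeta<\zeta'$. Then
$$\Delta(\xi,\eta)>\Delta(\eta,\zeta)>\Delta(\zeta,\zeta')=\Delta(\eta,\zeta').$$
By (1), the sets $R(\eta,\zeta)$ and $R(\eta,\zeta')$ differ only below $\min R(\xi,\eta)$. So (2) gives $\Delta(\eta,\zeta)=\Delta(\eta,\zeta')$, a contradiction.

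**Every chain of type $\omega^\omega+2$ has a triple of colour 1.** Let $e$ be its last element and $\zeta=\operatorname{dom}e$. Let $A_0$ be the set of domains of its first $\omega^\omega$ elements, and let $\delta=\sup A_0$. Then $\delta<\zeta$. Let $A_{j+1}$ be the set of limit points of $A_j$ in the ordinals, so that $\delta\in A_j$ for all $j\ge1$.

Put $k=\Delta(\delta,\zeta)+1$ and $\xi_0=\eta_0=\delta$. Choose $\xi_1,\eta_1,\dots,\xi_k,\eta_k$, in this order, with
$$\xi_j,\eta_j\in A_{k-j},\qquad \xi_j<\xi_{j-1},\qquad \xi_1<\eta_j<\eta_{j-1}.$$
Since $e$ is injective, $\Delta(\beta,\gamma)$ tends to infinity as $\beta$ increases to a limit ordinal $\gamma$. We can therefore arrange that the sets $a_j=R(\xi_j,\xi_{j-1})$ and $b_j=R(\eta_j,\eta_{j-1})$ satisfy
$$R(\delta,\zeta)<a_1<b_1<\dots<a_k<b_k,$$
where $a<b$ means $\max a<\min b$. By (1),
$$R(\xi_k,\delta)=\bigcup_j a_j,\qquad R(\eta_k,\delta)=\bigcup_j b_j,\qquad R(\eta_k,\zeta)=R(\delta,\zeta)\cup\bigcup_j b_j.$$
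The first two sets are disjoint, so (1) applied to $\xi_k<\eta_k<\delta$ gives $R(\xi_k,\eta_k)=\bigcup_j a_j$. Thus $\Delta(\xi_k,\eta_k)>\Delta(\eta_k,\zeta)=k-1$, and the value of $o$ is $k$. The triple with domains $\xi_k,\eta_k,\zeta$ has colour 1. ∎

## 3. Reduction to a tree

The rest of the paper proves Theorem A and Corollary C.

**Lemma 1.** If $P$ is non-special, there is a strictly increasing map into $P$ from a non-special tree $T$ in which every node has countably many predecessors.

*Proof.* Let $T$ consist of the countable well-ordered chains of $P$ that have a maximum, ordered by end-extension. The map is $t\mapsto\max t$. Suppose $f:T\to\omega$ is injective on chains. Well-order $T$ so that $f$ is nondecreasing; "least" refers to this well-order.

For $p\in P$, let $t^p_0$ be the least node with maximum $\le p$. As long as $\max t^p_i<p$, let $t^p_{i+1}$ be the least proper extension of $t^p_i$ with maximum $\le p$. If this never stopped, $u=\bigcup_i t^p_i\cup\{p\}$ would be a candidate at every step. The distinct integers $f(t^p_i)$ would then all be at most $f(u)$, which is impossible. So the process stops at some $k(p)$, with $\max t^p_{k(p)}=p$.

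Take $p_0<p_1<\cdots$ with $k(p_j)=k$ constant. By induction on $i\le k$, the sequence $(t_i^{p_j})_j$ is eventually nonincreasing in the well-order, hence eventually constant. For $i=k$ this is a contradiction. ∎

Colourings pull back along this map. So fix such a tree $T$, an integer $n\ge3$, and a colouring $c$ of its three-element chains with no $n$-element chain of colour 1.

Fix a regular $\kappa>2^{\aleph_0}$ with $T\in H:=H(\kappa)$. Fix a sufficiently large regular $\theta$ and Skolem functions for $H(\theta)$.

**Lemma 2.** There are a node $\tau\in T$ and a countable $M\prec H(\theta)$ containing $T,H,c$ and all predecessors of $\tau$, such that $\tau$ lies in no antichain belonging to $M$.

*Proof.* Otherwise each $t$ lies in an antichain $A_t$ from the Skolem hull of $\{T,H,c\}\cup\{s:s<t\}$. Let $N_s$ be the hull of $\{T,H,c\}\cup\{r:r\le s\}$, with a fixed enumeration in type $\omega$. For $t$ not a root, choose $f(t)<t$ with $A_t\in N_{f(t)}$, and let $g(t)$ be the index of $A_t$ there. Comparable nodes with the same values of $f$ and $g$ are equal.

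Put $h(t)=\langle g(t),g(f(t)),\dots,g(f^{k-1}(t))\rangle$, where $f^k(t)$ is a root. Suppose $s\le t$ and $h(s)=h(t)$. Then $f^k(s)=f^k(t)$, and downward induction gives $f^i(s)=f^i(t)$ for all $i\le k$. So $h$ has countable range and is injective on chains, a contradiction. ∎

Fix such $M$ and $\tau$, and put $m=M\cap H$. For $x\in H$, let
$$\operatorname{tp}(x)=\{A\in M:x\in A\subseteq H\}.$$

## 4. A reflecting tower of ultrafilters

### Points and spaces

A *point* is a triple $x=(m_x,t_x,\bar q)$, where $m_x\prec H$ is countable, $t_x\in T$, and $\bar q$ is a sequence of ultrafilters on $m_x$ of length $\ell(x)\le\omega+1$. Points belong to $H$. If $y\in m_x$ is a point, then $m_y\subseteq m_x$.

We use the following notation.

- For an ultrafilter $q$ on $m_x$ and any set $B$, "$B\in q$" means $B\cap m_x\in q$.
- $(x,q)$ is the point obtained by appending $q$ to the sequence of $x$.
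- For finite $j$, $x|j$ is obtained by cutting that sequence to length $j$.
- $q|j$ is the image of $q$ under $y\mapsto y|j$. It is again an ultrafilter on $m_x$.

A *space* is a set $X$ of points of equal length, with a possibly improper filter $\mathcal F_x$ on $X$ for each $x\in X$. We require that $X\cap m_x\in\mathcal F_x$ and that $\mathcal F_x$ has a base of open sets. Here $O$ is *open* if $O\in\mathcal F_y$ for all $y\in O$. One should think of $\mathcal F_x$ as the punctured neighbourhoods of $x$.

The *derived set* $A'$ of $A\subseteq X$ consists of those $x\in X$ for which $A$ meets every member of $\mathcal F_x$. The open bases give $A''\subseteq A'$. If $X\in M$, call $x\in X$ *reflecting* if $m_x=m$, and $x\in A'$ whenever $x\in A\subseteq X$ and $A\in M$.

For a space $X$ of points of length at most $\omega$, let
$$E(X)=\{(x,q):x\in X,\ q\supseteq\mathcal F_x\}.$$
We make $E(X)$ a space in two ways. The filter at $(x,q)$ is generated by the sets

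- **weak:** $\{(y,r)\in E(X)\cap m_x: y\in O,\ B\in r\}$, for $O\in\mathcal F_x$ open and $B\in q$;
- **strong:** $\{(y,r)\in E(X)\cap m_x: y\in B,\ B\in r\}$, for $B\in q$.

In each case the generating sets are open. Write $A^{\rm w}$ and $A^{\rm s}$ for the two derived sets.

Suppose $x\in X$, $A\subseteq E(X)$, and $V$ is an ultrafilter on $A\cap m_x$ containing $\{(y,r):y\in O\}$ for every $O\in\mathcal F_x$. Define an ultrafilter $q_V$ on $m_x$ by
$$B\in q_V\iff B\in r\text{ for $V$-almost all }(y,r).$$
It contains every open member of $\mathcal F_x$, so $(x,q_V)\in E(X)$. Every weak generating set at $(x,q_V)$ belongs to $V$. Hence
$$(x,q_V)\in A^{\rm w}.\tag{3}$$

### Weak reflection

Call $C\subseteq E(X)$ *closed* if $C^{\rm w}\subseteq C$ and each fibre $C_x=\{q:(x,q)\in C\}$ is closed in the Stone space $\beta m_x$. Finite intersections of closed sets are closed. Every set $A^{\rm w}$ is closed, and so is $\{(x,q)\in E(X):B\in q\}$ for each fixed $B$.

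Let $x$ be reflecting in $X\in M$. Call $q\supseteq\mathcal F_x\cup\operatorname{tp}(x)$ *maximal at $x$* if it has the following property:

> If $D\in M$ is closed and $D_x\cap C_x\neq\emptyset$ for every closed $C\in M$ containing $(x,q)$, then $(x,q)\in D$.

Call $(x,q)$ *good* if $q\supseteq\operatorname{tp}(x)$ and $(x,q)$ is reflecting in the weak space $E(X)$.

**Lemma 3.** If $x$ is reflecting in $X\in M$, then some $q$ is maximal at $x$. For every such $q$, the point $(x,q)$ is good.

*Proof.* By reflection, $\mathcal F_x\cup\operatorname{tp}(x)$ has the finite intersection property. Hence so do the fibres over $x$ of the closed sets $\{(y,r):B\in r\}$, for $B\in\operatorname{tp}(x)$. Extend these sets to a maximal family of closed sets from $M$ whose fibres over $x$ have the finite intersection property. By compactness some $q$ lies in all these fibres. This $q$ is maximal at $x$.

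Now let $q$ be maximal at $x$, and let $(x,q)\in A\in M$ with $A\subseteq E(X)$. Take any closed $C\in M$ containing $(x,q)$. The set $\{y:\exists r\ (y,r)\in A\cap C\}$ belongs to $\operatorname{tp}(x)$, so it meets $O\cap m$ for every $O\in\mathcal F_x$. For $y\in m$, elementarity gives a witness $r\in m$.

So there is an ultrafilter $V$ on $A\cap C\cap m$ to which (3) applies, and
$$(x,q_V)\in(A\cap C)^{\rm w}\subseteq A^{\rm w}\cap C.$$
Maximality, applied to $D=A^{\rm w}$, gives $(x,q)\in A^{\rm w}$. ∎

### Strong reflection

**Lemma 4.** Let $z$ be a reflecting point of finite length $k$ in a space $Z\in M$. Then there is $U\supseteq\operatorname{tp}(z)$ such that $(z,U)$ is reflecting in the strong space $E(Z)$.

*Proof.* Let $Y_k=Z$, and for $i\ge k$ let $Y_{i+1}$ be the weak space $E(Y_i)$. For $k\le j\le i$ and $y\in Y_i$, the preimage in $Y_i$ of a member of $\mathcal F_{y|j}$ belongs to $\mathcal F_y$.

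Let $Y$ consist of the points $y$ of length $\omega$ with $y|i\in Y_i$ for all $i\ge k$. It is a space, where $\mathcal F_y$ has as a base the sets
$$\{u\in Y\cap m_y:u|i\in O\}\qquad(i\ge k,\ O\in\mathcal F_{y|i}).$$
Define $\pi_i:E(Y)\to E(Y_i)$ by $\pi_i(y,r)=(y|i,r|i)$. All these objects belong to $M$.

List the subsets of $E(Y)$ that belong to $M$ as $\langle A_i:k\le i<\omega\rangle$, each infinitely often. Put $x_k=z$. Given $x_i$ reflecting in $Y_i$, use Lemma 3 to choose a good point $x_{i+1}=(x_i,q_i)$. **If some good extension of $x_i$ lies in $\pi_i[A_i]$, choose $x_{i+1}$ in $\pi_i[A_i]$.** Let $x\in Y$ be the point with $x|i=x_i$ for all $i\ge k$.

The point $x$ is reflecting in $Y$. Indeed, let $x\in A\in M$ with $A\subseteq Y$, and let $O\in\mathcal F_{x_i}$. The set $\{y|i:y\in A\}$ belongs to $\operatorname{tp}(x_i)$, so it has an element in $O\cap m$. By elementarity, that element is $y|i$ for some $y\in A\cap m$.

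Let $q$ be maximal at $x$, and put $U=q|k$. By Lemma 3, $(x,q)$ is good. Each $\pi_i(x,q)$ is then good as well, because sets in $M$ and weak neighbourhoods pull back to sets of the same kind. In particular $U\supseteq\operatorname{tp}(z)$.

**Claim.** Suppose $(x,q)\in A\in M$ with $A\subseteq E(Y)$. Let $O\in\mathcal F_x$, and let $\mathcal P$ be a finite partition of $Z$. Then there is $(y,r)\in A\cap m$ such that $y\in O$ and, for some $B\in\mathcal P$, both $y|k\in B$ and $B\in r|k$.

*Proof of the claim.* We may assume that $O=\{y\in Y\cap m:y|j\in O_j\}$ with $O_j\in\mathcal F_{x_j}$. Whenever $A_i=A$, the point $\pi_i(x,q)$ is a good extension of $x_i$ in $\pi_i[A]$. By construction, therefore, $x_{i+1}\in\pi_i[A]$.

There are infinitely many such $i\ge j$. Choose two of them, $i<l$, for which $q_i|k$ and $q_l|k$ contain the same $B\in\mathcal P$. The ultrafilter $q_l|(i+1)$ extends both $\operatorname{tp}(x_{i+1})$ and $\mathcal F_{x_{i+1}}$. With respect to it, almost every $(u,p)\in Y_{i+1}$ satisfies:

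- $(u,p)\in\pi_i[A]$, because this set belongs to $\operatorname{tp}(x_{i+1})$;
- $(u,p)\in m$, $u|j\in O_j$ and $B\in p|k$, because these conditions define a weak neighbourhood of $(x_i,q_i)$;
- $u|k\in B$, because $B\in q_l|k$.

Fix such a point. By elementarity it equals $\pi_i(y,r)$ for some $(y,r)\in A\cap m$. This proves the claim.

Now let $(z,U)\in S\in M$ with $S\subseteq E(Z)$. We must show that $(x,q)$ belongs to the set $D=\pi_k^{-1}[S^{\rm s}]$, which is in $M$.

First, $D$ is closed. If $(y,r)\notin D$, there is $B\in r|k$ such that no $(u,p)\in S\cap m_y$ has both $u\in B$ and $B\in p$. The same $B$ excludes from $D$ every $(y',r')$ with $m_{y'}\subseteq m_y$ and $B\in r'|k$. This shows both that $D_y$ is closed and that $(y,r)\notin D^{\rm w}$.

Let $C\in M$ be closed with $(x,q)\in C$. Apply the claim to $A=C\cap\pi_k^{-1}[S]$. As $O$ shrinks and $\mathcal P$ is refined, the sets of witnesses form a filter base on $A\cap m$. Extend it to an ultrafilter $V$. By (3), $(x,q_V)\in C$.

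Suppose $B\subseteq Z$ and $B\in q_V|k$. Then $V$-almost every $(y,r)$ has $B\in r|k$. Using the partition $\{B,Z\setminus B\}$, almost every $(y,r)$ also has $y|k\in B$. Moreover $\pi_k(y,r)\in S\cap m$. Hence $(x,q_V)\in D$.

Thus $C_x\cap D_x\ne\emptyset$ for every such $C$, and maximality gives $(x,q)\in D$. ∎

### The tower

Let $Z_0$ be the set of points of length 0. If $t_x$ is a root, let $\mathcal F_x$ be improper. Otherwise let it be generated by the sets
$$\{y\in Z_0\cap m_x:s<t_y<t_x\}\qquad(s<t_x).$$
These sets are open, so $Z_0$ is a space.

The point $z_0=(m,\tau,\emptyset)$ is reflecting. First, $\tau$ is not a root, since the roots form an antichain in $M$. Now let $z_0\in A\in M$ with $A\subseteq Z_0$, and let $s<\tau$. The set $\{t_y:y\in A,\ s<t_y\}$ belongs to $M$ and contains $\tau$. Its minimal elements form an antichain in $M$, so it contains some $t<\tau$. As $t\in M$, we have $t=t_y$ for some $y\in A\cap m$.

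Let $Z_{k+1}$ be the strong space $E(Z_k)$. Lemma 4 gives reflecting points $z_{k+1}=(z_k,U_k)$ with $U_k\supseteq\operatorname{tp}(z_k)$. From now on, $z$ denotes the point of length $\omega$ with $z|k=z_k$ for all $k$.

A *state* is $z$ or a member of some $Z_k$. For $j<\ell(x)$, write $U^x_j$ for the ultrafilter with index $j$ in the state $x$. States have the following properties.

- **(P1)** If $s<t_x$, then $U^x_j$-almost every $u$ lies in $Z_j\cap m_x$ and satisfies $s<t_u<t_x$.
- **(P2)** $U^x_j|i=U^x_i$ for $i\le j$.
- **(P3)** For $i+1<\ell(x)$, we have $B\in U^x_i$ if and only if $B\in U^u_i$ for $U^x_{i+1}$-almost every $u$.
- **(P4)** For $B\in M$, we have $B\in U^z_j$ if and only if $z|j\in B$.

Properties (P2) and (P3) hold because $U^x_{i+1}$ extends the strong filter at $(x|i,U^x_i)$. Property (P1) follows from (P2) and the definition of $Z_0$. Property (P4) restates $U_j\supseteq\operatorname{tp}(z_j)$.

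## 5. Every pattern has colour 0

We next describe the orders in which finitely many nodes can be chosen using these ultrafilters.

Take tokens $1,\dots,N$. A *position* $\bar x$ partitions the tokens into intervals, called *blocks*, and gives each block a state. Write $x_i$ for the state held by token $i$. The *initial position* has a single block, which holds $z$.

A *step* is a nonempty initial segment $I$ of a block. After the step, $I$ is a block, and the rest of the old block, if nonempty, is another. A *word* is a finite sequence of successive steps. It is *complete* if all blocks are singletons at the end. A position *admits* a word if each token $i$ occurs in at most $\ell(x_i)$ of its steps.

Let $\varphi\subseteq T^N$ belong to $M$, and let $\bar x$ admit $w$. Define $\bar x\models w\varphi$ by recursion.

- If $w$ is empty, it means $(t_{x_1},\dots,t_{x_N})\in\varphi$.
- If $w=Iv$ and the tokens in $I$ hold $x$, it means that $\bar x[I:=u]\models v\varphi$ for $U^x_j$-almost every $u$.

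Here $\bar x[I:=u]$ is the position after the step, with the block $I$ holding $u$. The index $j<\ell(x)$ is any number such that each token of $I$ occurs at most $j$ times in $v$.

By (P2) and induction on the length of $w$, the truth value does not depend on the choices of $j$. The same induction shows that it is unchanged when the state of a block is truncated, provided $w$ is still admitted.

Ultrafilter quantifiers commute with Boolean operations on $\varphi$. Also, if $\varphi$ depends only on the tokens in a set $J$, we may restrict to $J$: intersect all blocks and steps with $J$, and discard empty ones.

**Lemma 5.** The following operations preserve the truth value of $\bar x\models w\varphi$.

(a) Replacing two consecutive equal steps $II$ by $I$.

(b) Deleting all steps that contain token 3, provided that $N=3$, that $x_3=z$, and that every token outside the block of 3 holds a state in $M$.

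*Proof.* Neither operation removes a step that splits a block. So both produce admitted words and preserve completeness.

(a) It suffices to treat $w=IIv$. Let $d$ be the largest number of occurrences in $v$ of a token of $I$, and put
$$B=\{u\in Z_d:\bar x[I:=u]\models v\varphi\}.$$
The two statements are the two sides of (P3) for $B$.

(b) Use induction on the length of $w=Iv$. If $3\notin I$, almost every new state lies in $m$ by (P1), and the induction hypothesis applies after the step.

If $3\in I$, then $I$ is the whole block of 3. The set $B$ defined as above belongs to $M$, because the states held outside $I$ do. By (P4),
$$\bar x\models Iv\varphi\iff B\in U^z_d\iff z|d\in B\iff\bar x\models v\varphi.$$
Now apply the induction hypothesis to $v$. ∎

From now on, $\varphi$ is the set of increasing triples of colour 1.

**Lemma 6.** At the initial position on three tokens, $w\varphi$ fails for every complete word $w$.

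*Proof.* Suppose $w\varphi$ holds. Abbreviate the step $\{i\}$ to $i$. By Lemma 5, we may assume that no step contains 3 and no step is immediately repeated. Then $w=v$ or $w=\{1,2\}v$, where $v$ is a nonempty alternating word in $1$ and $2$ that begins with $1$. If $w=v$, completeness implies $v\ne1$.

Define a sequence of singleton steps on $n$ tokens by
$$\sigma=\begin{cases}(1\,2\cdots n)^r&\text{if }v=(1\,2)^r,\ r\ge1,\\ (1\,2\cdots n)^r(n\cdots2\,1)&\text{if }v=(1\,2)^r1,\ r\ge1,\\ \text{the empty sequence}&\text{if }v=1.\end{cases}$$
If $w=v$, put $W=\sigma$. Otherwise put
$$W=\{1,\dots,n-1\}\,\{1,\dots,n-2\}\cdots\{1\}\,\sigma.$$
In both cases $W$ is a word for the initial position on $n$ tokens.

Restrict $W$ to tokens $i<j<l$, rename them $1,2,3$, and apply Lemma 5. If $\sigma$ is nonempty, it reduces to $v$. The prefix, if present, reduces to $\{1,2\}\,1$. In every case, the whole restriction reduces to $w$.

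So each of the statements "tokens $i,j,l$ end at an increasing triple of colour 1" holds under the quantifiers given by $W$. Their finite conjunction holds too. Choosing witnesses for these quantifiers in turn gives an $n$-element chain of colour 1, contrary to the choice of $c$. ∎

## 6. The homogeneous chain

Let $\Sigma$ be the tree consisting of the empty sequence and all sequences $(k,a_1,\dots,a_j)$ of natural numbers with $0\le j\le k$. Put
$$\ell(\emptyset)=\omega,\qquad \ell(k,a_1,\dots,a_j)=k-j.$$
Let $\prec$ be the Kleene–Brouwer order: a sequence comes after its proper extensions, and incomparable sequences are ordered lexicographically. For $k\ge1$, the sequences beginning with $k$ have order type $\omega^k+1$. So $(\Sigma,\prec)$ has type $\omega^\omega+1$.

Enumerate $\Sigma$ in type $\omega$ so that each node follows its parent and its earlier siblings. In this order we choose states $x_\nu$, with $x_\emptyset=z$ and $x_\nu\in Z_{\ell(\nu)}\cap M$ for $\nu\ne\emptyset$.

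A triple $\nu_1\preceq\nu_2\preceq\nu_3$ of nodes already treated defines a position. Token $i$ holds $x_{\nu_i}$, and tokens share a block exactly when their nodes are equal. We maintain two conditions.

1. The map $\nu\mapsto t_{x_\nu}$ is strictly increasing from $\prec$ to the order of $T$.
2. At every such position, $w\varphi$ fails for every admitted complete word $w$.

Lemma 6 gives these conditions at the start.

Let $\nu$ be the next node and $\mu$ its parent. No treated node lies strictly between $\nu$ and $\mu$ in $\prec$. We show that $U^{x_\mu}_{\ell(\nu)}$-almost every $u$ can serve as $x_\nu$. By (P1), almost every $u$ lies in $Z_{\ell(\nu)}\cap M$ and preserves condition 1.

For condition 2, take a triple involving $\nu$ and a complete word $w$ that it admits. Let $I$ be the set of tokens at $\nu$. Replacing $\nu$ by $\mu$ gives a weakly increasing triple of treated nodes. At that position $I$ is a step, and $Iw$ is complete and admitted. So $Iw\varphi$ fails there. Evaluating its first step with $j=\ell(\nu)$ shows that, for almost every $u$, the statement $w\varphi$ fails at the new position.

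It remains to see that finitely many of these requirements imply all of them. There are finitely many triples to consider.

- If $\nu_3\ne\emptyset$, all three lengths are finite, so only finitely many words are admitted.
- If $\nu_3=\emptyset$, Lemma 5 applies for every $u\in M$. We need only consider words with no step containing 3 and no immediate repetition. As the triple involves $\nu$, we have $\nu_1\ne\emptyset$. At most $\ell(\nu_1)<\omega$ steps contain token 1, and every other step is $\{2\}$. There are finitely many such words.

We can therefore choose $u$ meeting all requirements, and the construction continues.

Finally, apply condition 2 to three distinct nodes and the empty word. It shows that every triple from $\{t_{x_\nu}:\nu\in\Sigma\}$ has colour 0. By condition 1, this set is a chain of type $\omega^\omega+1$. This proves Theorem A. ∎

For Corollary C, only closedness remains. Take $T=\omega_1$. By (P1), we can also arrange that the ordinals assigned to the children of each non-leaf $\mu$ are cofinal in $t_{x_\mu}$. The non-leaves are exactly the limit points of $(\Sigma,\prec)$. The embedding is then continuous, so its range is closed. ∎
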